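# Counting All Shortest Paths in Weighted Graphs in Near-Cubic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The problem #APSP asks for the exact number of shortest paths between every pair of vertices of an $n$-vertex graph. Chan, Vassilevska Williams and Xu (STOC 2023) solved it for weighted graphs in $O(n^{3.83})$ time, or $\tilde O(n^{15/4})$ time if $\omega=2$. We give a deterministic $\tilde O(n^3)$-time algorithm. This is optimal up to polylogarithmic factors, because the output can have $\Omega(n^3)$ bits. The only fast matrix multiplication we use is Strassen's. With schoolbook matrix multiplication the running time is still $n^{3+o(1)}$.

## 1. Introduction

Let $N(s,t)$ be the number of shortest paths from $s$ to $t$ in a weighted directed graph on $n$ vertices. These numbers can have $\Theta(n)$ bits, so the textbook dynamic program for all of them takes $\tilde O(n^4)$ time.

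We use the word RAM with $O(\log n)$-bit words, and we charge fully for arithmetic on long integers. Edge weights can be added and compared in constant time. The notation $\tilde O$ hides powers of $\log n$.

### Previous results

- For **unweighted** graphs, Chan, Vassilevska Williams and Xu [CVX21] solved #APSP in $\tilde O(n^3)$ time.
- For **weighted** graphs, the same authors [CVX23, §5.4] obtained deterministic time $O(n^{3.83})$ from their Triangle Decomposition Theorem. Their bound is $\tilde O(n^{15/4})$ even if the matrix multiplication exponent $\omega$ equals 2. We know of no later published improvement.
- Known tools imply a better randomized bound, although we have not seen it stated. For one source, the counts solve a triangular system with entries in $\{0,\pm1\}$. Storjohann's Las Vegas solver [Sto05] handles such a system in $n^{\omega+o(1)}$ time. This gives $n^{\omega+1+o(1)}$ in total, which is $n^{3.25+o(1)}$ with the recent bound $\omega\le 9/4$ [OAI26, Pas26].

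Later work has overtaken the other headline results of [CVX23] listed next. Fischer [Fis26] strengthened its conditional lower bounds. Alman and Vassilevska Williams [AV26] then refuted the underlying hypotheses, and gave polynomially faster algorithms for the problems in its counting equivalences. Its bound for preprocessed 3SUM was improved in [KPS25]. These results do not address the bottleneck of #APSP, which is the length of the counts.

### New results

**Theorem 1.** Consider a directed graph on $n$ vertices with real edge weights in which every cycle has positive weight. All counts $N(s,t)$ can be computed exactly and deterministically in $\tilde O(n^3)$ time.

If only schoolbook matrix multiplication is used, the time is $n^3\,2^{O(\sqrt{\log n\log\log n})}$.

The first bound is unconditionally optimal up to polylogarithmic factors, by the output-size argument of [CVX21]. Take $n/2$ layers of two vertices each, with all unit-weight edges from each layer to the next. A vertex in layer $i$ has $2^{j-i-1}$ shortest paths to a vertex in layer $j>i$. The output, written in binary, therefore has $\Omega(n^3)$ bits.

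**Corollary 2.** Each of the following can be computed exactly in deterministic $\tilde O(n^3)$ time:

- (a) the betweenness centrality of a given vertex in a graph as in Theorem 1;
- (b) the inverse of an $n\times n$ triangular integer matrix with unit diagonal and entries bounded by $n^{O(1)}$.

Part (a) was known for unweighted graphs [CVX21]. For (b), Storjohann's randomized algorithm for general integer matrices [Sto15] takes $(n^3\log\kappa)^{1+o(1)}$ time on such inputs. Here $\kappa$ is the condition number, which can be $2^{\Omega(n)}$.

### Method

The classical hitting-set method [UY91, Zwi02] uses $\tilde O(n/g)$ hubs to hit one shortest path for each pair that is at least $g$ hops apart. It does not apply to counting, since exponentially many other shortest paths may avoid the hubs.

We show that an exact analogue holds if negative coefficients are allowed. For every $g$ there is a set $H$ of at most $n/g$ vertices such that

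$$N(s,t)=Y(s,t)+\sum_{\substack{x\in H\\ x\text{ on a shortest }s\text{–}t\text{ path}}}F(s,x)\,N(x,t),$$

where the integers $Y(s,t)$ and $F(s,x)$ have only $\tilde O(g)$ bits. The number of hubs times the bit length is $\tilde O(n)$, and this is the source of the cubic bound.

Section 4 proves a statement of this kind for triangular matrices. Applying it separately to each source would be too slow. Section 5 therefore covers all the single-source problems by small shared pieces. Section 6 shrinks the hub set until it is empty.

Several ingredients adapt known ideas:

- The product $\otimes$ is the counting product of [CVX23] with the distances held fixed.
- The recursion in Lemma 4 is of the type used to sample spanning trees in matrix multiplication time [CMN96].
- Log-determinant potentials, as in Lemma 5, are standard in online row sampling [CMP16].
- The rounding in Lemma 6 resembles Seysen's size reduction [Sey93].

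The proofs use only four outside results: the Floyd–Warshall algorithm, the greedy hitting-set algorithm, Strassen's algorithm [Str69], and near-linear-time integer multiplication [SS71].

## 2. Preliminaries

Logarithms are to base 2, and $n\ge2$. All bit lengths below are at most $n^{O(1)}$, so an arithmetic operation on $p$-bit numbers costs $\tilde O(p)$.

Let $\theta=\log 7<2.808$ if we use Strassen's algorithm, and $\theta=3$ if we use the schoolbook method. Two $m\times m$ matrices with $p$-bit entries can be multiplied in $\tilde O(m^\theta p)$ time.

For a matrix or vector $M$, let $\|M\|$ be the sum of the absolute values of its entries. This norm is submultiplicative, and it dominates the spectral or Euclidean norm $\|M\|_2$. We write $M[B,B']$ for a submatrix, and $M[B]=M[B,B]$. *Unitriangular* means upper triangular with unit diagonal.

### The shortest-path product

We may assume the graph is strongly connected. Otherwise, add every missing edge with a weight exceeding twice the sum of all absolute weights. This does not change the counts for reachable pairs, and the other counts are reset to 0 at the end.

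Let $V$ be the vertex set. In $O(n^3)$ time, compute all distances $d(s,t)$ and all intervals

$$[s,t]=\{u\in V: d(s,u)+d(u,t)=d(s,t)\}.$$

We have $s,t\in[s,t]$. Since cycles have positive weight, $[s,s]=\{s\}$. For all $s,x,u,v$,

$$x\in[s,u]\text{ and }u\in[s,v]\iff x\in[s,v]\text{ and }u\in[x,v].\tag{1}$$

Indeed, by the triangle inequality, each side is equivalent to $d(s,x)+d(x,u)+d(u,v)=d(s,v)$.

For $V\times V$ matrices define

$$(P\otimes Q)(s,t)=\sum_{u\in[s,t]}P(s,u)\,Q(u,t).$$

This product is bilinear, has identity $I$, and is associative by (1). It also satisfies

$$\|P\otimes Q\|\le\|P\|\,\|Q\|,\qquad (P\otimes Q)(s,s)=P(s,s)\,Q(s,s).\tag{2}$$

Let $A(u,v)=1$ if $u\ne v$ and $uv$ is an edge of weight $d(u,v)$. Let $A(u,v)=0$ otherwise. Classifying shortest paths by their first edge gives

$$N=I+A\otimes N.\tag{3}$$

Write $u\le_s v$ if $u\in[s,v]$. This is a partial order. It is transitive by (1), and antisymmetric because cycles have positive weight.

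For $S\subseteq V$, an $S\times S$ matrix $T$, and $s\in S$, define

$$T_s(u,v)=\begin{cases}T(u,v)&\text{if }u\le_s v,\\0&\text{otherwise.}\end{cases}$$

If $y$ is row $s$ of an $S\times S$ matrix $Y$, then row $s$ of $Y\otimes T$ is the ordinary product $yT_s$. Here and later, matrices are padded with zeros when needed.

For $s,x\in S$, let $\Pi_{s,x}$ be the diagonal 0/1 matrix that keeps the coordinates $v\in S$ with $x\le_s v$. Comparing entries and using (1) gives

$$\Pi_{s,x}\,T_s=T_x\,\Pi_{s,x}.\tag{4}$$

This identity lets the source $s$ reuse work done for the source $x$.

## 3. Two numerical routines

In this section $m\le n$, and $p\ge\log n$ is an integer. The matrix $\Gamma$ is symmetric and $m\times m$, has dyadic rational entries of $O(p)$ bits, and satisfies $2^{-p}I\preceq\Gamma\preceq2^pI$.

**Lemma 3.** In $\tilde O(m^\theta p^2)$ time one can compute a matrix $X$ with $O(p)$-bit entries such that $\|X-\Gamma^{-1}\|_2\le2^{-p}$.

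Enlarging $p$ by a constant factor gives any accuracy $2^{-O(p)}$ within the same time bound.

*Proof.* We use Newton's iteration. Put $X_0=2^{-p}I$. Let $X_{t+1}$ be $X_t(2I-\Gamma X_t)$ with its entries rounded to multiples of $2^{-4p-2}$.

Put $e_t=\|I-\Gamma X_t\|_2$ and $\delta=2^{-2p-2}$. Since $I-\Gamma X(2I-\Gamma X)=(I-\Gamma X)^2$ and $m\le 2^p$, we have

$$e_0\le1-4\delta,\qquad e_{t+1}\le e_t^2+\delta.$$

If $e_t\le1-\gamma$ with $4\delta\le\gamma\le\frac12$, then $e_{t+1}\le1-\frac54\gamma$. So $e_t\le\frac12$ after $O(p)$ steps. From then on $e_{t+1}\le e_t/2+\delta$, so $e_t\le3\delta$ after $O(p)$ more steps. At that point

$$\|X_t-\Gamma^{-1}\|_2\le2^p\cdot3\delta\le2^{-p}.$$

Throughout, $\|X_t\|_2\le2^{p+1}$, so all numbers have $O(p)$ bits. ∎

**Lemma 4.** The following online process can be run in total time $\tilde O(m^\theta p^2)$. The indices $v$ of $\Gamma$ are visited once each, in an order known in advance. At $v$, we output $(\Gamma^{-1})_{vv}$ for the current $\Gamma$, to within a factor of 2. We are then told whether to add 1 to $\Gamma_{vv}$.

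*Proof.* For a set $J$ of indices with complement $\bar J$, the Schur complement is

$$\mathrm{Sc}(\Gamma,J)=\Gamma[J]-\Gamma[J,\bar J]\,\Gamma[\bar J]^{-1}\,\Gamma[\bar J,J].$$

It satisfies $z^\top\mathrm{Sc}(\Gamma,J)z=\min\{w^\top\Gamma w: w|_J=z\}$. This gives the following standard properties.

- It is homogeneous in $\Gamma$ and monotone under $\preceq$.
- Its eigenvalues lie between the extreme eigenvalues of $\Gamma$.
- $\mathrm{Sc}(\mathrm{Sc}(\Gamma,J),J')=\mathrm{Sc}(\Gamma,J')$ for $J'\subseteq J$.
- $\mathrm{Sc}(\Gamma+D,J)=\mathrm{Sc}(\Gamma,J)+D$ if $D$ is supported on $J\times J$.
- $\mathrm{Sc}(\Gamma,\{v\})=1/(\Gamma^{-1})_{vv}$.

Write $M'\approx_\epsilon M$ if $2^{-\epsilon}M\preceq M'\preceq2^\epsilon M$. This relation is preserved by taking Schur complements, and by adding the same positive semidefinite matrix to both sides. Put $\eta=1/(\lceil\log m\rceil+1)$.

We recurse on intervals $J$ of the visiting order. A call at depth $t$ receives a matrix $M\approx_{t\eta}\mathrm{Sc}(\Gamma,J)$, where $\Gamma$ is the current matrix. If $J=\{v\}$, it outputs $1/M$. Otherwise it splits $J$ into halves $J_1,J_2$ and does the following.

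1. Recurse on $J_1$ with a matrix $M_1\approx_\eta\mathrm{Sc}(M,J_1)$.
2. Let $D$ be the diagonal matrix of the increments made during step 1. Recurse on $J_2$ with a matrix $M_2\approx_\eta\mathrm{Sc}(M+D,J_2)$.

The listed properties maintain the invariant. Since $t\eta\le1$, every output is correct to within a factor of 2.

All the matrices $M$ and $M+D$ have eigenvalues in $[2^{-p-1},2^{p+2}]$. It therefore suffices to compute symmetric $M_1,M_2$ with additive spectral error at most $\eta2^{-p-2}$. Lemma 3 does this in $\tilde O(|J|^\theta p^2)$ time, and we round to the same $O(p)$-bit precision at every depth. Summing over the recursion gives the stated bound. ∎

## 4. Common hubs for many triangular matrices

In this section, $S$ is a set of $k\le n$ indices, and $b\ge\log n$ and $g\ge1$ are integers.

We are given a nonempty list $\mathcal F$ of $n^{O(1)}$ unitriangular integer matrices $T$ with $\|T\|\le2^b$. Each $T$ is indexed by its own nonempty ordered subset $J_T\subseteq S$. The orders need not agree with one another. Put

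$$\Phi=\sum_{T\in\mathcal F}|J_T|^\theta.$$

The inverse of such a matrix can have entries of about $kb$ bits. We first show that deleting a common $1/g$ fraction of the columns reduces the logarithm of every condition number to $\tilde O(gb)$.

**Lemma 5.** In $\tilde O(k+\Phi(gb)^2)$ time one can find a set $H\subseteq S$ with $|H|\le k/g$ and an integer $\mu=O(gb\log^2n)$ with the following property. For every $T\in\mathcal F$ and every real column vector $w$ on $J_T$ that vanishes on $H$,

$$\|w\|_2\le2^\mu\|Tw\|_2 .$$

*Proof.* Set

$$R=\Big\lfloor\log\sum_T|J_T|\Big\rfloor+1,\qquad\tau=8gbR,\qquad\mu=\tau R+1.$$

Each $T$ has a set $B_T$ of *active* indices, initially $J_T$. Initially $H$ is empty. We run rounds until no index is active.

**One round.** Let $W=\sum_T|B_T|$. For each $T$ with $B_T\neq\emptyset$, form

$$\Gamma_T=T[B_T]^\top T[B_T]+2^{-2\mu}I.$$

Scan $S$ in a fixed order, running Lemma 4 with $p=2\mu$ on all the $\Gamma_T$ in step.

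At $v$, say that $T$ *complains* if $v\in B_T$ and the estimate of $(\Gamma_T^{-1})_{vv}$ exceeds $2^{\tau+1}$. For $v\in B_T$, a complaint implies $(\Gamma_T^{-1})_{vv}>2^\tau$, and the absence of one implies $(\Gamma_T^{-1})_{vv}\le2^{\tau+2}$.

If at least $W/(2k)$ matrices complain, we *select* $v$. This means that we put $v$ in $H$ and add 1 to $(\Gamma_T)_{vv}$ for every $T$ with $v\in B_T$.

After the scan, $v$ remains active for $T$ exactly when $T$ complained about $v$ and $v$ was not selected.

**Number of rounds.** Each $v$ remains active for fewer than $W/(2k)$ matrices. So $W$ at least halves in each round, and there are at most $R$ rounds. Lemma 4 now gives the time bound.

**Size of $H$.** Within a round, consider the potential $\sum_T\log\det\Gamma_T$.

It is nonnegative at the start, since $\det T[B_T]=1$. Every diagonal entry of $\Gamma_T$ is always at most $2^{2b}+2\le2^{3b}$. By Hadamard's inequality, the potential never exceeds $3bW$.

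Adding 1 to $(\Gamma_T)_{vv}$ multiplies $\det\Gamma_T$ by $1+(\Gamma_T^{-1})_{vv}$. Each selection therefore raises the potential by at least $\tau W/(2k)$. So a round makes at most $6bk/\tau$ selections, and $|H|\le6bkR/\tau\le k/g$.

**The inequality.** Fix $T$ and a vector $w$ that vanishes on $H$. Put

$$\epsilon=\|Tw\|_2+2^{-\mu}\|w\|_2.$$

Let $a_t$ be the Euclidean norm of $w$ on the indices that are inactive for $T$ after $t$ rounds. Thus $a_0=0$.

Let $B$ be the active set in round $t+1$, and let $w_B=w|_B$. The diagonal increments occur only where $w$ vanishes. So at every moment of this round,

$$(w_B^\top\Gamma_Tw_B)^{1/2}\le\|T[B]w_B\|_2+2^{-\mu}\|w\|_2\le\epsilon+2^ba_t.$$

The last step uses $T[B]w_B=(Tw)|_B-T[B,J_T\setminus B]\,w|_{J_T\setminus B}$.

Suppose $v$ becomes inactive in this round. If $v$ was selected, then $w(v)=0$. Otherwise $T$ did not complain about $v$. Taking $\Gamma_T$ at the moment $v$ was scanned, Cauchy–Schwarz gives

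$$|w(v)|\le\big((\Gamma_T^{-1})_{vv}\big)^{1/2}(w_B^\top\Gamma_Tw_B)^{1/2}\le2^{\tau/2+1}(\epsilon+2^ba_t).$$

Since $k\le2^b$ and $\tau\ge8b$, it follows that

$$a_{t+1}+\epsilon\le\big(1+\sqrt k\,2^{\tau/2+1+b}\big)(a_t+\epsilon)\le2^\tau(a_t+\epsilon).$$

After at most $R$ rounds all indices are inactive. Hence

$$\|w\|_2\le2^{\tau R}\epsilon=2^{\mu-1}\|Tw\|_2+\tfrac12\|w\|_2,$$

and the claim follows by rearranging. ∎

We now turn this bound over the reals into an exact identity over the integers. An **$H$-inverse** of $T$ is a square *integer* matrix $Y$ such that $YT$ agrees with $I$ in every column outside $H$.

**Lemma 6.** In $\tilde O(k+\Phi(gb)^2)$ time one can find a set $H\subseteq S$ with $|H|\le k/g$ and, for each $T\in\mathcal F$, an $H$-inverse $Y$ with $\log\|Y\|=O(gb\log^3n)$.

*Proof.* Recursively halve the ordered index set of every $T\in\mathcal F$, and add all the resulting diagonal blocks to the list. This multiplies $\Phi$ by $O(\log n)$. Apply Lemma 5 to the enlarged list to obtain $H$ and $\mu$.

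We build unitriangular $H$-inverses from the bottom up. For a $1\times1$ block take $Y=(1)$. For a larger block, with halves $J_1$ and $J_2$, write

$$T=\begin{pmatrix}T_1&T_{12}\\0&T_2\end{pmatrix},\qquad Y=\begin{pmatrix}Y_1&X\\0&Y_2\end{pmatrix},$$

where $Y_i$ is the $H$-inverse already found for $T_i$.

For a matrix $M$ with columns indexed by $J_2$, let $M^\circ$ be its restriction to the columns $J_2\setminus H$. Put $C=-Y_1T_{12}$ and $Z=T_2^\circ$. Then $Y$ is an $H$-inverse of $T$ provided that $X$ is integral and

$$XZ=C^\circ.$$

If $J_2\subseteq H$, take $X=0$. Otherwise, Lemma 5 says that $Z$ has full column rank and least singular value at least $2^{-\mu}$. So the real matrix

$$X^*=C^\circ(Z^\top Z)^{-1}Z^\top$$

satisfies $X^*Z=C^\circ$ and $\|X^*\|_2\le2^{\mu+b}\|Y_1\|$.

Compute an integer matrix $X_0$ that is within 1 of $X^*$ in every entry. Let $\Delta$ be the integer matrix $C-X_0T_2$ with its columns in $H$ set to zero. Then $\Delta^\circ=(X^*-X_0)Z$, so $\|\Delta\|\le n^22^b$. This bound does not depend on $Y_1$. Define

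$$X=X_0+\Delta Y_2.$$

Since $Y_2Z=I^\circ$, we get $XZ=X_0Z+\Delta^\circ=C^\circ$, as required.

To bound the size, let $K=\max(\|Y_1\|,\|Y_2\|)\ge1$. Then

$$\|Y\|\le2K+n^2(2^{\mu+b}K+1)+n^22^bK\le5n^22^{\mu+b}K.$$

The recursion has depth at most $\lceil\log n\rceil$, so $\log\|Y\|=O(gb\log^3n)$.

Finally, to find $X_0$ it suffices to approximate $(Z^\top Z)^{-1}$ using Lemma 3 with a suitable $p=O(gb\log^3n)$. A block of size $m$ thus costs $\tilde O(m^\theta(gb)^2)$. Summing over the blocks gives the time bound. ∎

## 5. Sharing the work among sources

We need a decomposition of partial orders. Every element counts as its own predecessor and its own successor.

**Lemma 7.** Let $U$ be a poset with at most $n$ elements, each having at most $D$ predecessors, where $D\le 2n$ is a power of two. In $\tilde O(|U|^2)$ time one can partition $U$ into *layers* $\Lambda_1,\dots,\Lambda_\ell$ with $\ell=O(\log^2n)$, and write each layer as a union of possibly overlapping *patches*, so that:

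1. If $u\le v$, $u\in\Lambda_i$ and $v\in\Lambda_j$, then $i\le j$.
2. Each patch is upward closed within its layer.
3. Each patch has at most $2D$ elements, and the patch sizes sum to at most $2|U|$.

*Proof.* We repeatedly delete an upward closed subset of the remaining poset and make it a layer. Listing the layers in reverse order of deletion gives property 1.

In the remaining poset, the average number of successors is at most $D$. Let $Z$ be the set of elements with at most $2D$ remaining successors. This set is upward closed and contains at least half of the remaining elements. It therefore suffices to delete $Z$ using $O(\log n)$ layers, and then repeat.

We run one phase for each $c=2D,D,D/2,\dots,1$. At the start of phase $c$, every element of $Z$ has at most $c$ remaining successors.

In phase $c$, scan the elements $z\in Z$ once. If $z$ has more than $c/2$ unmarked remaining successors, form a patch from all its remaining successors, marked or not, and mark them. After the scan, the marked elements form a layer. Delete them from $Z$ and from the poset.

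Every surviving element of $Z$ now has at most $c/2$ remaining successors, so the invariant holds for the next phase. After phase $c=1$, the set $Z$ is empty.

Each patch is upward closed in the poset as it stood during its phase. This gives property 2 and shows that the deleted layer is upward closed. A patch formed in phase $c$ has at most $c$ elements, of which more than $c/2$ were newly marked. This gives property 3. Each phase takes $O(|U|^2)$ time. ∎

**Proposition 8.** Let $S\subseteq V$ have size $k\ge1$. Let $T$ be an $S\times S$ integer matrix with unit diagonal and $\|T\|\le2^b$, where $b\ge\log n$. Let $g\ge1$ be an integer.

In $\tilde O(k^3+k^\theta(gb)^2)$ time one can compute a set $H\subseteq S$ with $|H|\le k/g$ and a data structure with the following guarantee. Given $s\in S$, in $\tilde O(k^2gb)$ time it returns row vectors $y,f\in\mathbb Z^S$ such that

$$e_s=yT_s+f,\qquad\operatorname{supp}f\subseteq H,\qquad\|y\|,\|f\|\le2^{O(gb\log^6n)}.$$

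Here $e_s$ is the unit row vector at $s$.

*Proof.* For $s,v\in S$, let $\nu(s,v)=|[s,v]\cap S|$. This is the number of $\le_s$-predecessors of $v$ in $S$. By (1), $x\le_s v$ implies $[x,v]\subseteq[s,v]$. Hence

$$x\le_sv\ \Longrightarrow\ \nu(x,v)\le\nu(s,v).\tag{5}$$

**Step 1: preprocessing.** Let $m$ range over the powers of two with $1\le m\le k$. For each $m$, greedily find a set $X_m\subseteq S$ that meets $[s,v]\cap S$ whenever $\nu(s,v)\ge m$. There are at most $k^2$ such sets, so $|X_m|=O((k/m)\log n)$, and the time is $\tilde O(k^3)$.

For each $x\in X_m$, put

$$U_{m,x}=\{v\in S:\nu(x,v)<2m\}.$$

Apply Lemma 7 to the poset $(U_{m,x},\le_x)$ with $D=2m$. Also list its comparable pairs, of which there are at most $2mk$. There are $\tilde O(k)$ pairs $(m,x)$, so this takes $\tilde O(k^3)$ time in total.

For each patch $B$ of $U_{m,x}$, order $B$ by $\nu(x,\cdot)$. This order extends $\le_x$, so $T_x[B]$ is unitriangular. Let $\mathcal F$ be the list of all these matrices, over all $m$, $x$ and $B$. By property 3 of Lemma 7,

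$$\Phi\le\sum_m|X_m|\cdot2k\cdot(4m)^{\theta-1}=\tilde O\Big(\sum_mk^2m^{\theta-2}\Big)=\tilde O(k^\theta).$$

Apply Lemma 6 to $\mathcal F$. Within the claimed time, it produces one set $H$ with $|H|\le k/g$ and an $H$-inverse of every patch matrix. Each of these inverses has norm at most $K=2^{O(gb\log^3n)}$.

**Step 2: a solver for each $(m,x)$.** Fix $m$ and $x\in X_m$, and write $U=U_{m,x}$.

*Claim.* Given an integer row vector $r$ supported on $U$, one can find an integer row vector $z$ supported on $U$ such that

$$(zT_x)(v)=r(v)\ \text{ for all }v\in U\setminus H,\qquad\|z\|\le K'\|r\|,\tag{6}$$

where $K'=2^{O(gb\log^5n)}$. This takes $\tilde O(km)$ operations on integers of magnitude at most $K'(\|r\|+1)$.

To prove the claim, start with $z=0$ and maintain the residual $\rho=(r-zT_x)|_U$. Process the layers of $U$ in increasing order.

At layer $\Lambda_i$, assign each of its elements to one patch containing it. This splits $\rho|_{\Lambda_i}$ into vectors $\rho_B$ with disjoint supports, where $\rho_B$ is supported on the patch $B$. Let $Y_B$ be the $H$-inverse of $T_x[B]$. Add $\sum_B\rho_BY_B$ to $z$.

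The vector $(\rho_BY_B)T_x$ equals $\rho_B$ on $B\setminus H$, by the definition of an $H$-inverse. It vanishes on $\Lambda_i\setminus B$ by property 2, and on all earlier layers by property 1. So the update makes $\rho$ zero on $\Lambda_i\setminus H$ and leaves it unchanged on earlier layers. After the last layer, the equality in (6) holds.

One layer adds at most $K\|\rho\|$ to $\|z\|$ and multiplies $\|\rho\|$ by at most $1+2^bK$. There are $O(\log^2n)$ layers, which gives the bound on $K'$.

The products with the matrices $Y_B$ take $O(\sum_B|B|^2)=O(km)$ operations in total. Each residual update takes $O(km)$ operations, using the list of comparable pairs. This proves the claim.

**Step 3: answering a query $s$.** Start with $y=0$ and maintain $f=e_s-yT_s$. Process $m=1,2,4,\dots$ in order, with the following invariant before step $m$:

$$f(v)=0\quad\text{for all }v\in S\setminus H\text{ with }\nu(s,v)<m.$$

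The invariant is vacuous for $m=1$.

In step $m$, let $r$ be the restriction of $f$ to $\{v:m\le\nu(s,v)<2m\}$. Assign each such $v$ to some $x\in X_m\cap[s,v]$. This splits $r=\sum_{x\in X_m}r_x$ into vectors with disjoint supports. Every $v$ in the support of $r_x$ satisfies $x\le_sv$, and so lies in $U_{m,x}$ by (5).

Apply the solver for $(m,x)$ to $r_x$, obtaining $z_x$. Then update

$$y\leftarrow y+\sum_{x\in X_m}z_x\Pi_{s,x}.$$

By (4), this subtracts $\sum_xz_xT_x\Pi_{s,x}$ from $f$. Consider $v\in S\setminus H$ with $\nu(s,v)<2m$, and any $x\in X_m$.

- If $x\le_sv$, then $v\in U_{m,x}$ by (5). So $(z_xT_x\Pi_{s,x})(v)=r_x(v)$ by (6).
- Otherwise, both $(z_xT_x\Pi_{s,x})(v)$ and $r_x(v)$ are zero.

Thus exactly $r(v)$ is subtracted from $f(v)$. This makes $f(v)$ zero if $\nu(s,v)\ge m$, and leaves it zero if $\nu(s,v)<m$. The invariant now holds for $2m$. In the last step $2m>k$, so the final $f$ is supported on $H$.

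Each step adds at most $K'\|f\|$ to $\|y\|$ and multiplies $\|f\|$ by at most $1+2^bK'$. There are $O(\log n)$ steps, so all norms are at most $2^{O(gb\log^6n)}$.

Step $m$ uses $|X_m|\cdot\tilde O(km)+O(k^2)=\tilde O(k^2)$ arithmetic operations. The query time is therefore $\tilde O(k^2gb)$. ∎

Take $S=V$ and $T=I-A$, and query every source. This gives $I=Y\otimes T+F$. By (3), $T\otimes N=I$, so $N=Y+F\otimes N$. This is the hub identity stated in the introduction.

## 6. The algorithm

A **representation** is a triple $(S,P,Q)$, where $S\subseteq V$ and $P,Q$ are integer $V\times V$ matrices, such that:

- $N=P+Q\otimes N$;
- $Q$ has zero diagonal;
- all columns of $Q$ outside $S$ are zero.

An integer $b$ is a *bit bound* for the representation if $\|P\|+\|Q\|+n\le2^b$.

By (3), $(V,I,A)$ is a representation with bit bound $O(\log n)$. If $S$ is empty, then $P=N$.

**Proposition 9.** Suppose we are given a representation with $|S|=k\ge1$ and bit bound $b$, and a power of two $G\ge2$. In time

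$$\tilde O\big(n^2kb+k^\theta(Gb)^2\big)$$

one can compute a representation $(S',P',Q')$ with $|S'|\le k/G$ and bit bound $O(Gb\log^6n)$.

*Proof.* For $B\subseteq V$, let $I_B$ be the diagonal 0/1 indicator matrix of $B$. Put

$$T=I_S-I_S\otimes Q.$$

This matrix is supported on $S\times S$, has unit diagonal there, and satisfies $\|T\|\le2^b$. The representation gives

$$T\otimes N=I_S\otimes P.\tag{7}$$

Put $H_0=S$. For $j=1,\dots,\log G$, apply Proposition 8 to this same matrix $T$ with $g=2^j$. This yields a set $H_j\subseteq S$ with $|H_j|\le k/2^j$. These sets need not be nested.

Query the $j$-th data structure **only at the sources in $H_{j-1}$**. Collect the answers as the rows of matrices $Y_j$ and $F_j$, whose other rows are zero. Then

$$I_{H_{j-1}}=Y_j\otimes T+F_j,$$

and all columns of $F_j$ outside $H_j$ are zero. Multiply on the right by $N$. Using (7) and $Y_j\otimes I_S=Y_j$, we get

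$$I_{H_{j-1}}\otimes N=Y_j\otimes P+F_j\otimes N.\tag{8}$$

Starting from $P_0=P$ and $Q_0=Q$, compute

$$P_j=P_{j-1}+Q_{j-1}\otimes(Y_j\otimes P),\qquad Q_j=Q_{j-1}\otimes F_j.\tag{9}$$

Return the last triple $(H_j,P_j,Q_j)$, stopping early if $H_j$ is empty.

**Correctness.** Suppose $(H_{j-1},P_{j-1},Q_{j-1})$ is a representation. Then $Q_{j-1}=Q_{j-1}\otimes I_{H_{j-1}}$, so (8) gives

$$N=P_{j-1}+Q_{j-1}\otimes(Y_j\otimes P+F_j\otimes N)=P_j+Q_j\otimes N.$$

The columns of $Q_j$ outside $H_j$ are zero, and its diagonal is zero by (2). So $(H_j,P_j,Q_j)$ is a representation.

**Bit lengths.** By (2),

$$\|Q_j\|\le\|Q\|\prod_{i\le j}\|F_i\|,\qquad\|P_j\|\le\|P_{j-1}\|+\|Q_{j-1}\|\,\|Y_j\|\,\|P\|.$$

We have $\|Y_i\|,\|F_i\|\le2^{O(2^ib\log^6n)}$, and these exponents form a geometric series. So the $j$-th triple has bit bound $O(2^jb\log^6n)$.

**Time.** Building all the data structures takes $\tilde O(k^3+k^\theta(Gb)^2)$ time.

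The queries at level $j$ take $|H_{j-1}|\cdot\tilde O(k^22^jb)=\tilde O(k^3b)$ time.

We evaluate the three products in (9) directly from the definition. The matrix $Y_j$ has at most $|H_{j-1}|$ nonzero rows, and $Q_{j-1}$ has at most $|H_{j-1}|$ nonzero columns. So each product takes $O(n^2|H_{j-1}|)$ operations on numbers of $\tilde O(2^jb)$ bits, which is $\tilde O(n^2kb)$ time.

There are $O(\log n)$ levels and $k\le n$, so the stated bound follows. ∎

### Proof of Theorem 1

Start from $(V,I,A)$. Apply Proposition 9 repeatedly, with a fixed $G$, until $S$ is empty. Then output $P$.

After $t$ applications, the size $k$ and the bit bound $b$ satisfy

$$k\le n/G^t,\qquad b\le (c\,G\log^6n)^t\cdot c\log n$$

for an absolute constant $c$. So there are at most $t^*=\lfloor\log n/\log G\rfloor+1$ applications. Throughout,

$$kb\le nL,\qquad\text{where }L=(c\log^6n)^{t^*}\cdot c\log n.$$

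Also $k^\theta b^2=k^{\theta-2}(kb)^2\le n^\theta L^2$. The total time is therefore

$$\tilde O\big(n^3L+n^\theta G^2L^2\big).$$

*With Strassen's algorithm*, take $G$ to be the power of two in $(n^{1/11},2n^{1/11}]$. Then $t^*\le11$, so $L$ is polylogarithmic. Moreover $\theta+2/11<2.99$. The total time is $\tilde O(n^3)$.

*With schoolbook multiplication*, take $\log G=\Theta(\sqrt{\log n\log\log n})$. Then both $G$ and $L$ are $2^{O(\sqrt{\log n\log\log n})}$, which gives the second bound.

Every step is deterministic. The edge weights are used only in the $O(n^3)$ additions and comparisons of Section 2. ∎

### Proof of Corollary 2

(a) The betweenness centrality of $v$ is

$$\sum\frac{N(s,v)\,N(v,t)}{N(s,t)},$$

where the sum is over pairs $s,t\ne v$ such that $v$ lies on a shortest $s$–$t$ path.

The vertices of a shortest path from $s$ appear in $\le_s$ order, so the path is determined by its vertex set. Hence every count is at most $2^n$. We thus have at most $n^2$ fractions of $O(n)$ bits each. Adding them along a balanced binary tree takes $\tilde O(n^3)$ time.

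(b) After transposing if necessary, write the matrix as $I-A$ with $A$ strictly upper triangular. Take $V=\{1,\dots,n\}$ and $d(i,j)=|i-j|$. On upper triangular matrices, $\otimes$ is then the ordinary product. So $N=(I-A)^{-1}$ satisfies (3).

The algorithm used only (3) and the fact that $A$ is an integer matrix with zero diagonal and $\|A\|\le n^{O(1)}$. It therefore computes $N$ in $\tilde O(n^3)$ time. ∎

The power of $\log n$ in Theorem 1 is large, and we have not tried to optimize it.
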